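\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\rra}{\rightrightarrows}
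\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}

\begin{document}

\title[A criterion for semi-ampleness]
{On a Nakai--Moishezon criterion for semi-ampleness and Hodge line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a line bundle on a complex projective scheme is semi-ample if and only if it has non-negative Iitaka dimension on every subvariety and a fixed power of it is trivial on every one-dimensional subscheme on which it is numerically trivial. The same holds over a base. We deduce characteristic zero forms of theorems of Keel and of Cascini--Tanaka, a criterion for finite generation, and a necessary and sufficient condition for the semi-ampleness of a Hodge line bundle which needs no integral structure.
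\end{abstract}

\maketitle

\section{Introduction}

Unless stated otherwise, schemes are of finite type over $\BC$ and points are closed points.

Let $f:X\to S$ be a projective morphism and $L$ a line bundle on $X$. We call a closed subscheme of $X$ {\it null} if its image in $S$ is finite and $L$ has degree zero on every curve in it. Our main result characterizes semi-ampleness.

\begin{thm}[Semi-ampleness criterion]\label{main}
Let $f:X\to S$ be a projective morphism of schemes and $L$ a line bundle on $X$. Consider the following conditions, in which $V$ runs over the positive-dimensional subvarieties of the closed fibers of $f$.
\begin{itemize}
\item[(A)] $\kappa(V,L|_V)\ge 0$ for every $V$.
\item[(A$'$)] $L$ is $f$-nef, and whenever $L^{\dim V}\cdot V=0$, a very general point of $V$ lies on a null curve contained in $V$.
\item[(B)] There is an integer $N>0$ such that $L^N|_C\cong\CO_C$ for every null subscheme $C\subset X$ of dimension one.
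\end{itemize}
Then $L$ is $f$-semi-ample if and only if {\rm (A)} and {\rm (B)} hold, and also if and only if {\rm (A$'$)} and {\rm (B)} hold.
\end{thm}

\begin{rem}
The Iitaka dimension is computed on the normalization of $V$. When there are no null curves, the theorem reduces to the Nakai--Moishezon criterion. Reducible and non-reduced subschemes enter only in (B), and only in dimension one. They cannot be left out; see Example \ref{examples}.
\end{rem}

The question comes from the theory of generalized pairs. The divisors arising there, such as $K_X+B+M$ and the moduli part of the canonical bundle formula, are often nef without being semi-ample. Gongyo and Takayama \cite{GT} use metrics with vanishing Lelong numbers as a substitute for semi-ampleness, and so obtain finite generation for a class of generalized klt pairs. They also point out that finite generation fails for generalized lc pairs. Theorem \ref{main} identifies all the obstructions to semi-ampleness, with no assumption on the singularities or on the canonical divisor.

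The main step is the following descent theorem.

\begin{thm}[{=Theorem \ref{descent}}]\label{descent-intro}
Let $f$ and $L$ be as above, and let $\pi:X'\to X$ be a projective surjective morphism. If $\pi^*L$ is semi-ample over $S$ and $L$ satisfies {\rm (B)}, then $L$ is $f$-semi-ample.
\end{thm}

Already when $\pi$ is the normalization, one has to divide the ample model of $\pi^*L$ by an equivalence relation generated by finite correspondences. Such a relation can be infinite, and in characteristic zero even a finite one need not have a quotient \cite{Ko}. We show that (B) excludes both problems. The correspondences act on $H^0(Z,A^m)$, where $(Z,A)$ is the ample model. Under (B), the trace of a correspondence other than the diagonal is a polynomial in $m$ of degree less than $\dim Z$. Hence the correspondences are linearly independent operators on one fixed finite-dimensional space, and so there are only finitely many. This is modeled on Burnside's proof that a linear group of finite exponent is finite. The nilpotent structure is treated by a form of Bott's vanishing theorem.

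Next, we use Theorem \ref{main} to study Hodge line bundles. For these, the infinitesimal part of (B) is automatic.

\begin{thm}[{=Theorem \ref{hodge}}]\label{hodge-intro}
Let $X$ be a smooth projective variety and $D$ a simple normal crossing divisor. Let $\BV$ be a polarized real or complex variation of Hodge structure on $X\setminus D$ with unipotent local monodromies, whose deepest non-zero Hodge bundle has rank one. Let $L$ be the canonical extension of this line bundle. Then $L$ is semi-ample if and only if it satisfies {\rm (A)} or {\rm (A$'$)}, and a fixed positive power of $L$ is trivial on every reduced null subscheme of dimension one.
\end{thm}

This applies to the moduli part in Kawamata's semi-positivity theorem, where the boundary may have negative coefficients (Corollary \ref{moduli}).

Let us compare with earlier work. In positive characteristic, a nef line bundle is semi-ample as soon as it is so on its exceptional locus (Keel \cite{Ke}), and relative semi-ampleness can be tested on fibers (Cascini--Tanaka \cite{CT}). Both statements are false over $\BC$. Witaszek's mixed characteristic versions \cite{W22,W24} therefore assume semi-ampleness in characteristic zero, and Birkar's version \cite{Bi} assumes it on a thickening of the exceptional locus. Corollary \ref{keel} shows that over $\BC$ the missing condition lives on curves.

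Floris \cite{Fl} related the semi-ampleness of the moduli part on a reducible divisor to the finiteness of an equivalence relation. For {\it integral} variations, the sufficiency in Theorem \ref{hodge-intro} is, up to the form of the hypotheses, the theorem of Bakker--Filipazzi--Mauri--Tsimerman \cite[Theorem 1.6]{BFMT}. They prove it by o-minimal GAGA and deduce the b-semi-ampleness conjecture from it. Their integrability and torsion conditions are the model for (A$'$) and (B). The closest general statement we know is the criterion of Hu--Liu--Shen \cite[Theorem 3.1]{HLS}, which they apply to Hodge line bundles. It starts from an algebraic equivalence relation on $X$, and assumes that a fixed power of $L$ is trivial on a saturated analytic neighborhood of each class. In Theorem \ref{main} no relation and no neighborhood is given, and the finiteness of the relation is part of what is proved. Our final induction, which separates the big case from the case of a variety covered by null curves, follows \cite{Ke,CT,HLS}.

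Finally, we mention what is not proved here. We do not know whether $N$ in (B) may be allowed to depend on $C$. Also, our finite generation criterion (Corollary \ref{fg}) concerns nef and big divisors, and it does not decide the finite generation of generalized canonical rings in intermediate Kodaira dimension.

\section{Preliminary}

Theorems \ref{main} and \ref{descent-intro} are local on $S$. In Sections 2--4 we therefore assume that $S$ is affine, that all schemes are projective over $S$, and that all morphisms are $S$-morphisms. The completed stalk of a coherent sheaf $\CG$ at $z$ is written $\wh\CG_z$. We use the theorem on formal functions \cite[4.1.5]{EGA} freely.

\subsection{Null subschemes}

\begin{dfn}
A line bundle $L$ on $X$ is {\it formally trivial} if it is trivial on the formal completion of $X$ along every null closed subset.
\end{dfn}

This property passes to powers and to arbitrary pull-backs.

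\begin{lem}\label{curves}
Condition {\rm (B)} holds with the integer $N$ if and only if $L^N$ is formally trivial.
\end{lem}

\begin{proof}
One direction is clear. For the other, we may assume $N=1$. Let $V$ be a connected null subscheme, embedded in some $\BP^r$. Let $x\in V$ and $\CG=\fm_x\ot L|_V$. By Serre duality,
$$H^1(V,\CG)^*=\mathrm{Ext}^{r-1}(\CG,\omega_{\BP^r}).$$
We compute this group with the Cousin complex of $\omega_{\BP^r}$. It is an injective resolution, and its term of degree $r-1$ is a direct sum of sheaves supported on curves \cite{Ha}. So each element of a basis is represented by a homomorphism from $\CG$ whose image has support of dimension at most one. The intersection of their kernels has the form $J\ot L$, where $J\subset\fm_x$ defines a subscheme $C\subset V$ with $\dim C\le 1$. By construction the map
$$H^1(V,J\ot L)\to H^1(V,\CG)$$
is zero. Choose a trivialization of $L|_C$. The obstruction to extending its value at $x$ to a section of $L|_V$ lies in the image of this map. Hence $L|_V$ has a section which is non-zero at $x$. This section vanishes nowhere, because $V$ is connected and null.

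Thus $L$ is trivial on each infinitesimal neighborhood $V_k$ of a null closed set $V$. The spaces $H^0(V_k,L)$ are finite-dimensional, so their images in $H^0(V_\red,L)$ stabilize, and every element of the stable image lifts to the inverse limit. The stable image contains a nowhere vanishing section.
\end{proof}

\begin{lem}\label{contraction}
Let $L$ be formally trivial, and let $g:X\to Z$ be a morphism with $g_*\CO_X=\CO_Z$ whose closed fibers are null. Then $A=g_*L$ is a formally trivial line bundle and $g^*A=L$.
\end{lem}

\begin{proof}
A trivialization of $L$ along $g^{-1}(z)$ identifies $\wh A_z$ with $\wh\CO_{Z,z}$. So $A$ is invertible and $g^*A=L$. If $V\subset Z$ is null for $A$, then $g^{-1}(V)$ is null for $L$. A trivialization along $g^{-1}(V)$ descends by the theorem on formal functions.
\end{proof}

In particular, if $L$ is semi-ample and formally trivial, there is a morphism $g:X\to Z$ with $g_*\CO_X=\CO_Z$ and $L=g^*A$ for an ample $A$. We call it the {\it contraction} of $(X,L)$. Its closed fibers are the maximal connected null sets.

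\begin{lem}\label{pullback}
Let $\pi:X'\to X$ be a morphism.

{\rm (1)} Each of {\rm (A)} and {\rm (A$'$)} passes from $L$ to $\pi^*L$, and from $\pi^*L$ to $L$ if $\pi$ is surjective.

{\rm (2)} If $\pi$ is surjective, $X$ is normal and $\pi^*L$ is semi-ample, then $L$ is semi-ample.
\end{lem}

\begin{proof}
(1) Let $V'\to V$ be a surjection of projective varieties. It preserves the Iitaka dimension and nefness. If it is generically finite, it also preserves the vanishing of the top self-intersection number and the property of being covered by null curves. Otherwise $V'$ is covered by contracted curves, which are null. If $\pi$ is surjective, every $V$ is dominated by a generically finite $V'\subset X'$. This gives (1). Part (2) is well known and follows from Stein factorization and norms; see \cite{Fu,CT}.
\end{proof}

\subsection{Polarized relations}

\begin{dfn}\label{relation}
A {\it polarized relation} $T\rra Z$ consists of two finite morphisms $a,b:T\to Z$, an ample line bundle $A$ on $Z$, and an isomorphism $\phi:b^*A\to a^*A$. The schemes may be reducible and non-reduced.

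(1) A section $s$ of $A^m$ is {\it invariant} if $\phi^m(b^*s)=a^*s$. The relation is {\it free} if the invariant global sections of positive degree have no common zero.

(2) The relation has {\it trivial holonomy} if, for every finite set $\Sigma\subset Z$, there are generators $e_z\in\wh A_z$ for $z\in\Sigma$ such that
$$\phi(b^*e_{b(t)})=a^*e_{a(t)}\quad\text{in }(a^*A)^\wedge_t$$
for all $t\in T$ with $a(t),b(t)\in\Sigma$.
\end{dfn}

Trivial holonomy passes to closed subschemes of $T$, and to relations which map to $T\rra Z$ by compatible finite morphisms.

\begin{exmp}\label{derivation}
Let $\CR$ be a coherent sheaf on $Z$. A {\it derivation of $A$ with values in $\CR$} is a pair of an $\CO_S$-linear derivation $\partial:\CO_Z\to\CR$ and an additive map $\nabla:A\to\CR\ot A$ with
$$\nabla(us)=u\nabla s+\partial u\ot s.$$
It extends to all $A^m$ by the Leibniz rule, and to completed stalks by continuity. Let
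$$T=\Spec_Z\big(\CO_Z/\mathrm{Ann}\,\CR\oplus\CR\big)$$
with $\CR^2=0$. Put $a^*u=(u,0)$, $b^*u=(u,\partial u)$ and $\phi(b^*s)=a^*s+\nabla s$. This is a polarized relation with $\dim T=\dim\Supp\CR$. Its invariant sections are those killed by $\nabla$. It has trivial holonomy if and only if each $\wh A_z$ has a generator killed by $\nabla$. In that case we say that $\nabla$ has trivial holonomy.
\end{exmp}

The next lemma lets us impose a relation one piece at a time.

\begin{lem}\label{quotient}
Let $T\rra Z$ have trivial holonomy, and let $T'\subset T$ be a closed subscheme such that $T'\rra Z$ is free. Then there are a finite morphism $q:Z\to Y$ and an ample line bundle $A_Y$ with $q^*A_Y=A$ such that

{\rm (1)} on $T'$ we have $qa=qb$, and $\phi$ is the identity;

{\rm (2)} the polarized relation $T\rra Y$ given by $qa,qb,A_Y,\phi$ has trivial holonomy.

\noindent If $T\rra Y$ is free, then so is $T\rra Z$.
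\end{lem}

\begin{proof}
Choose finitely many $T'$-invariant sections of one degree without common zero. They define a finite morphism $h:Z\to\BP^r_S$ with $ha=hb$ on $T'$. Let $Y$ be the relative spectrum of the coherent algebra
$$\ker\big(a^*-b^*:h_*\CO_Z\to(ha)_*\CO_{T'}\big),$$
and let $q:Z\to Y$ be the resulting finite surjection. Then $qa=qb$ on $T'$. Let $A_Y\subset q_*A$ be the kernel of the $\CO_Y$-linear map
$$a^*-\phi b^*:q_*A\to(qa)_*(a^*A|_{T'}).$$

Let $\Sigma_Y\subset Y$ be finite, and choose generators $e_z$ as in Definition \ref{relation} for $\Sigma=q^{-1}(\Sigma_Y)$. For $y\in\Sigma_Y$, put $e_y=(e_z)_{q(z)=y}\in(q_*A)^\wedge_y$. Multiplication by $e_y$ identifies the completions at $y$ of the two maps above. As completion is exact, $(A_Y)^\wedge_y=\wh\CO_{Y,y}\,e_y$. So $A_Y$ is invertible and $q^*A_Y=A$, whence $A_Y$ is ample and (1) holds. The $e_y$ verify (2). The last assertion follows by pulling back invariant sections.
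\end{proof}

\section{Invariant sections}

The goal of this section is the following.

\begin{thm}\label{free}
A polarized relation with trivial holonomy is free.
\end{thm}

\subsection{Basic estimate: Traces}

The next lemma is a qualitative form of the Woods Hole trace formula (cf.\ \cite{SGA5}). We give a proof, since neither the scheme nor the fixed locus is assumed to be smooth.

\begin{lem}\label{trace}
Let $S=\Spec\BC$, let $a,b:W\to Z$ and $(A,\phi)$ be a polarized relation, and let $t:a_*\CO_W\to\CO_Z$ be $\CO_Z$-linear. Put
$$U_m=t\circ\phi^m\circ b^*\in\mathrm{End}\,H^0(Z,A^m).$$
Let $F\subset W$ be the scheme-theoretic equalizer of $a$ and $b$, and suppose that $\phi|_F$ is the identity. Let $m_0$ be such that $H^i(Z,A^m)=0$ for $i>0$ and $m\ge m_0$. Then, for $m\ge m_0$, $\tr U_m$ is a polynomial in $m$ of degree at most $\dim F$. It is zero if $F=\emptyset$.
\end{lem}

\begin{proof}
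Let $p_1,p_2:Z\times Z\to Z$ be the projections and $\Delta$ the diagonal. Let $\omega^\bullet$ be the dualizing complex of $Z$, and $\int:\BH^0(Z,\omega^\bullet)\to\BC$ its trace map. Put
$$\CW=(a,b)_*\CO_W,\qquad \CP=p_1^*A\ot p_2^*A^{-1}.$$
We view $\phi$ as an invertible section of $\CW\ot\CP$. By Grothendieck duality \cite{Ha}, $t$ corresponds to a morphism $\theta:\CW\to p_1^!\CO_Z=p_2^*\omega^\bullet$. For $m\ge m_0$, the K\"unneth formula and Serre duality give
$$\BH^0(Z\times Z,\CP^m\ot p_2^*\omega^\bullet)=H^0(Z,A^m)\ot H^0(Z,A^m)^*.$$
By the definition of $\theta$, the class $\theta(\phi^m)$ corresponds to $U_m$. The duality pairing is restriction to $\Delta$ followed by $\int$. Hence
$$\tr U_m=\int\Delta^*\theta(\phi^m).$$

Let $\CK=L\Delta^*\CW$, and let $1\in\BH^0(Z,\CK)$ be the image of the unit section. Since $\Delta^*\CP$ is canonically trivial, multiplication by $\phi$ induces an automorphism $u$ of $\CK$. Then
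$$\tr U_m=\int(L\Delta^*\theta)\big(u^m(1)\big).$$
The cohomology sheaves of $\CK$ are $\mathcal{T}or_j(\CW,\CO_\Delta)$. They are $\CW$-modules killed by the ideal of $\Delta$, that is, modules over $\CO_F$. As $\phi|_F$ is the identity, $u$ acts trivially on them. The hypercohomology spectral sequence gives a $u$-stable filtration of $\BH^0(Z,\CK)$ whose graded pieces are subquotients of
$$H^j\big(Z,\mathcal{T}or_j(\CW,\CO_\Delta)\big),\qquad 0\le j\le\dim F.$$
Thus $(u-1)^{\dim F+1}=0$ on $\BH^0(Z,\CK)$. The lemma follows from the binomial expansion of $u^m$.
\end{proof}

\subsection{Normal case}

\begin{prop}\label{normal}
Theorem \ref{free} holds if $T$ and $Z$ are normal of the same pure dimension $d$.
\end{prop}

\begin{proof}
{\it Step 1. The generated relation.}
Adding to $T$ its transpose and a copy of $Z$ changes neither the invariant sections nor the triviality of the holonomy. We may also assume that any two components of $Z$ are linked by a chain of components of $T$, because an invariant section on one such block extends by zero.

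Let $T_n=T\times_{b,Z,a}\cdots\times_{b,Z,a}T$ be the scheme of paths of length $n$. The two end points and the composite of the $\phi$'s make $T_n\rra Z$ a polarized relation, whose data we again denote by $a,b,\phi$. It has trivial holonomy: enlarge $\Sigma$ by the intermediate points of the finitely many paths with ends in $\Sigma$.

Let $\mathfrak G$ be the countable set of images in $Z\times Z$ of the $d$-dimensional irreducible components of all $T_n$. For $\Gamma\in\mathfrak G$, fix such a component $W_\Gamma$ with its reduced structure, and let $n_\Gamma$ be its degree over $\Gamma$.

Write $z\sim w$ if there is a path with ends $z$ and $w$. The path gives an isomorphism $\phi_{zw}:A(w)\to A(z)$ of fibers. By trivial holonomy, $\phi_{zw}$ does not depend on the path. Hence $\phi_{zy}\phi_{yw}=\phi_{zw}$. All maps involved are finite. So the class of a very general point $z$ consists of very general points, and it is the disjoint union of the finite sets
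$$\Gamma(z)=\{w\ ;\ (z,w)\in\Gamma\},\qquad\Gamma\in\mathfrak G.$$

\step{Step 2. Finiteness of $\mathfrak G$ when $S=\Spec\BC$.}
For $s\in H^0(Z,A^m)$ and very general $z$, put
$$(U_\Gamma s)(z)=\sum_{w\in\Gamma(z)}\phi_{zw}^m\,s(w).$$
Since $Z$ is normal, the field trace gives a map $t:a_*\CO_{W_\Gamma}\to\CO_Z$, and $U_\Gamma=n_\Gamma^{-1}\,t\circ\phi^m\circ b^*$. In particular, $U_\Gamma$ is an endomorphism of $H^0(Z,A^m)$.

The $d$-dimensional components of $\Gamma\times_Z\Gamma'$ map onto members of $\mathfrak G$. Using $\phi_{zy}\phi_{yw}=\phi_{zw}$, we get a finite sum
$$U_\Gamma U_{\Gamma'}=\sum_{\Gamma''}c_{\Gamma\Gamma'}^{\Gamma''}\,U_{\Gamma''}.$$
Here $c_{\Gamma\Gamma'}^{\Gamma''}\ge 0$ counts the intermediate points over a very general point of $\Gamma''$, and is independent of $m$. The diagonal $\Delta_i$ of some component $Z_i$ of $Z$ occurs in this sum if and only if $\Gamma'$ is the transpose $\Gamma^t$.

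Choose $m_0$ as in Lemma \ref{trace}. It depends only on $(Z,A)$. For a graded endomorphism $U$ of the finite-dimensional space
$$\mathcal H=\bigoplus_{j=0}^dH^0(Z,A^{m_0+j}),$$
put
$$\tau(U)=\sum_{j=0}^d(-1)^{d-j}\binom dj\tr\big(U\,|\,H^0(Z,A^{m_0+j})\big).$$
By trivial holonomy, $\phi$ is the identity on the equalizer $F$ of $a,b:W_\Gamma\to Z$; this can be checked in the complete local rings of $F$. If $\Gamma$ is not one of the $\Delta_i$, then $\dim F<d$, and Lemma \ref{trace} gives $\tau(U_\Gamma)=0$. On the other hand, $U_{\Delta_i}$ is the projection onto the sections over $Z_i$, so that $\tau(U_{\Delta_i})=A^d\cdot Z_i>0$.

Therefore $\tau(U_\Gamma U_{\Gamma'^t})$ is zero for $\Gamma\ne\Gamma'$ and positive for $\Gamma=\Gamma'$. So the $U_\Gamma$ are linearly independent in $\mathrm{End}\,\mathcal H$, and $\mathfrak G$ is finite.

\step{Step 3. Finiteness of $\mathfrak G$ in general.}
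All components of $Z$ and of $T$ have the same image $S_0\subset S$. For very general $s\in S_0$, the fibers $Z_s$ and $T_s$ are normal of pure dimension $e=d-\dim S_0$, and $T_s\rra Z_s$ has trivial holonomy. Each $\Gamma_s$ has dimension $e$, and its $e$-dimensional components belong to the set $\mathfrak G$ of $T_s\rra Z_s$. Distinct $\Gamma$'s have no such component in common. So Step 2 implies that $\mathfrak G$ is finite.

\step{Step 4. Norms.}
The classes of very general points are now finite, of a common cardinality $r$. Let $k=\prod_\Gamma n_\Gamma$. For $s\in H^0(Z,A^m)$, put
$$P(s)(z)=\prod_{w\sim z}\big(\phi_{zw}^m\,s(w)\big)^k.$$
On each component of $Z$, this is a product of powers of the norms of $\phi^mb^*s$ along the maps $a:W_\Gamma\to Z$. So it is a regular section of $A^{mkr}$. It is invariant at very general points of the reduced scheme $T$, hence invariant. Given $z_0\in Z$, choose $s$ which is non-zero on the finite set $\bigcup_\Gamma\Gamma(z_0)$. Then $P(s)(z_0)\ne0$.
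\end{proof}

\subsection{General case}

We need the following version of Bott's vanishing theorem (cf.\ \cite{BB}).

\begin{lem}\label{bott}
Let $Y$ be a variety, $A$ an ample line bundle, and $(\partial,\nabla)$ a derivation of $A$ with values in a torsion-free sheaf $\CR$. If $\nabla$ has trivial holonomy, then $\partial=0$ and $\nabla=0$.
\end{lem}

\begin{proof}
Let $\CR_0$ and $\CK$ be the image and the kernel of the map $\Omega^1_{Y/S}\to\CR$ induced by $\partial$. Let $e$ be a local generator of $A$ at $y$. Write $e=ue_y$ with $u\in\wh\CO_{Y,y}^*$ and $\nabla e_y=0$. Then $\nabla e/e=\partial u/u$ lies in the completion of $\CR_0$, hence in $\CR_0$. So it suffices to show $\CR_0=0$.

If $e_i=g_{ij}e_j$ are local generators, then
$$\partial g_{ij}/g_{ij}=\nabla e_i/e_i-\nabla e_j/e_j.$$
So the class $[dg_{ij}/g_{ij}]\in H^1(Y,\Omega^1_{Y/S})$ vanishes in $H^1(Y,\CR_0)$, and therefore comes from $H^1(Y,\CK)$.

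Suppose $\CR_0\ne0$. Let $n$ be the dimension of $Y$ over its image in $S$. Then $n\ge1$, and $\CK$ has rank less than $n$. Let $\mu:F\to Y$ be a resolution of an irreducible component of a general fiber. The image $\CK'$ of $\mu^*\CK\to\Omega^1_F$ has rank less than $n$, and $c_1(\mu^*A)\in H^1(F,\Omega^1_F)$ comes from $H^1(F,\CK')$. As $\CK'^{\ot n}\to\Omega^n_F$ is zero, we get $c_1(\mu^*A)^n=0$. This contradicts the ampleness of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
We use induction on $d=\dim T$. The case $T=\emptyset$ is clear.

\step{Step 1. Reduced $T$.}
Write $T=T'\cup T''$, where $T'$ is the union of the $d$-dimensional components and $T''$ is the union of the others. A section is invariant if it is so on $T'$ and on $T''$. By Lemma \ref{quotient} and induction, it suffices to treat $T'$. So let $T$ have pure dimension $d$.

Let $Z_0=a(T)\cup b(T)$ with its reduced structure. Sections vanishing on $Z_0$ are invariant and have no common zero outside $Z_0$. Sections on $Z_0$ of large degree extend to $Z$. So we may assume $Z=Z_0$.

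Let $\ol Z$ and $\ol T$ be the normalizations, and let $C\subset Z$ and $\ol C\subset\ol Z$ be the conductor subschemes. The maps $a,b$ lift to $\ol T\rra\ol Z$. Consider the polarized relation
$$\ol T\sqcup\ol C\rra\ol Z\sqcup C,$$
where the two maps on $\ol C$ are the inclusion into $\ol Z$ and the projection to $C$, and $\phi$ is the identity there. It has trivial holonomy. A section on $Z$ is the same as a pair of sections on $\ol Z$ and $C$ which agree on $\ol C$. So the new relation has the same invariant sections as $T\rra Z$. Its part $\ol T$ is free by Proposition \ref{normal}. Since $\dim\ol C<d$, we conclude by Lemma \ref{quotient} and induction.

\step{Step 2. Reduction to a derivation.}
For general $T$, filter the nilradical of $\CO_T$ by ideals whose successive quotients are torsion-free sheaves on subvarieties of $T$. By Step 1 and induction on the length of the filtration, we may assume that $T'\rra Z$ is free, where $T'\subset T$ is defined by an ideal $I$ which is a torsion-free sheaf on a subvariety. This ideal is killed by the nilradical, so $I^2=0$.

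By Lemma \ref{quotient}, we may assume that $a=b$ and $\phi=\mathrm{id}$ on $T'$. Then
$$\partial=b^*-a^*,\qquad\nabla=\phi b^*-a^*$$
form a derivation of $A$ with values in $\CR=a_*I$. It has trivial holonomy, and the invariant sections are those killed by $\nabla$. The sheaf $\CR$ is torsion-free on a subvariety $Y\subset Z$ with $\dim Y\le d$.

\step{Step 3. Conclusion.}
Let $J$ be the ideal of $Y$. Sections of $J^2\ot A^m$ are killed by $\nabla$, so there is no common zero outside $Y$. Since $J\CR=0$, the map $\partial|_J$ is $\CO_Z$-linear. Let $\CR_1\subset\CR$ be its image, and let $\CR_2\subset\CR$ be the saturation of $\CR_1$ on $Y$.

Modulo $\CR_2$, our derivation induces a derivation of $A|_Y$ with values in the torsion-free sheaf $\CR/\CR_2$. This is zero by Lemma \ref{bott}. So $\nabla$ takes values in $\CR_2$. The induced derivation with values in $\CR_2/\CR_1$ has trivial holonomy, and $\dim\Supp(\CR_2/\CR_1)<d$. By Example \ref{derivation} and induction, for each $y\in Y$ there is $s\in H^0(Z,A^m)$ with
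$$s(y)\ne0,\qquad\nabla s\in H^0(Z,\CR_1\ot A^m).$$
Taking powers, we may assume $m\gg0$. Then $\nabla$ maps $H^0(Z,J\ot A^m)$ onto $H^0(Z,\CR_1\ot A^m)$, by Serre vanishing. So there is $s'\in H^0(Z,J\ot A^m)$ with $\nabla s'=\nabla s$. The section $s-s'$ is invariant and non-zero at $y$.
\end{proof}

\section{Semi-ampleness criterion}

We first prove the descent theorem.

\begin{thm}\label{descent}
Let $\pi:X'\to X$ be surjective. If $L$ satisfies {\rm (B)} and $\pi^*L$ is semi-ample, then $L$ is semi-ample.
\end{thm}

\begin{proof}
By Lemma \ref{curves}, we may assume that $L$ is formally trivial.

\step{Step 1. Thickenings.}
We show that $L$ is semi-ample if $L|_{X_\red}$ is. It suffices to treat a closed subscheme $X_0\subset X$, defined by an ideal $I$ with $I^2=0$, such that $L|_{X_0}$ is semi-ample. Let $g:X_0\to Z$ be the contraction, so that $L|_{X_0}=g^*A$. Put $\CR=R^1g_*I$. The exact sequences
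$$0\to I\ot L^m\to L^m\to L^m|_{X_0}\to0$$
give connecting maps $\nabla:A^m\to\CR\ot A^m$ for $m\ge0$. Computing with \v Cech cocycles, one sees that they satisfy the Leibniz rule. So they form a derivation of $A$.

This derivation has trivial holonomy. Indeed, let $z\in Z$, and let $\mathfrak v\subset\CO_X$ be the ideal of the fiber $g^{-1}(z)$. A trivialization of $L$ on the completion of $X$ along this fiber restricts to a generator $e_z$ of $\wh A_z$. If $e\in A_z$ is congruent to $e_z$ modulo $\fm_z^k$, then $e$ lifts to a section of $L/\mathfrak v^kL$. Hence $\nabla e$ maps to zero in $H^1\big(I/(I\cap\mathfrak v^k)\ot L\big)$. By the Artin--Rees lemma and the theorem on formal functions, the inverse limit of these groups is $(\CR\ot A)^\wedge_z$. So $\nabla e_z=0$.

By Theorem \ref{free}, the sections killed by $\nabla$ have no common zero. For $m\gg0$ we have $H^1(Z,g_*I\ot A^m)=0$, so that $H^1(X,I\ot L^m)$ injects into $H^0(Z,\CR\ot A^m)$. Hence high powers of these sections lift to $X$.

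\step{Step 2. Gluing.}
We use induction on $\dim X$. By Step 1, we may assume that $X$ is reduced. Let $\ol X$ be the normalization, and let $C\subset X$ and $\ol C\subset\ol X$ be the conductor subschemes. The pull-back of $L$ is semi-ample on $\ol X$ by Lemma \ref{pullback}\,(2), hence also on $\ol C$. It is semi-ample on $C$ by induction. Let
$$g:\ol X\sqcup C\to Z,\qquad h:\ol C\to T$$
be the contractions, and write $g^*A$ for the pull-back of $L$. The maps $\ol C\to\ol X$ and $\ol C\to C$ induce $a,b:T\to Z$. Both $a^*A$ and $b^*A$ are identified with the ample line bundle $h_*(L|_{\ol C})$. So we get a polarized relation. By the exact sequence
$$0\to\CO_X\to\CO_{\ol X}\oplus\CO_C\to\CO_{\ol C}\to0,$$
its invariant sections of degree $m$ are exactly the elements of $H^0(X,L^m)$.

Let $\Sigma\subset Z$ be finite. The image of $g^{-1}(\Sigma)$ in $X$ is null. Choose a trivialization $\epsilon$ of $L$ on the completion along this image. Its pull-back gives generators $e_z\in\wh A_z$ for $z\in\Sigma$. If $a(t),b(t)\in\Sigma$, then $a^*e_{a(t)}$ and $\phi(b^*e_{b(t)})$ are both the pull-back of $\epsilon$ to the completion of $\ol C$ along $h^{-1}(t)$. So the holonomy is trivial, and $L$ is semi-ample by Theorem \ref{free}.
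\end{proof}

The next proposition passes from (A) to (A$'$). In numerical dimension one, it corresponds to the fact that a divisor with formally trivial normal bundle moves (cf.\ \cite{Ne}).

\begin{prop}\label{move}
Let $X$ be a smooth projective variety of dimension $n$, and let $L$ be a formally trivial nef line bundle with $L^n\cdot X=0$. Let $s$ be a section of $L$ whose zero scheme $E$ is a non-zero divisor. Suppose that $L|_{kE}$ is semi-ample for every $k\ge1$. Then a general point of $X$ lies on a null curve.
\end{prop}

\begin{proof}
{\it Step 1. Formal functions.}
Let $g_k:kE\to Z_k$ be the contractions. They have the same set-theoretic fibers, and the induced maps $Z_1\to Z_k$ are finite and bijective. Let $Y$ be an irreducible component of $Z_1$ with its reduced structure, and put $d=\dim Y$. Since $L$ is nef and $L^{n-1}\cdot E=0$, we have $d\le n-2$.

In characteristic zero, each $Y\to Z_k$ is generically unramified. Choose a smooth point $z\in Y$ which lies on no other component of $Z_1$, and at which all these countably many maps are unramified. Let $\fX$ be the completion of $X$ along $V=g_1^{-1}(z)$. Then
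$$H^0(\fX,\CO_\fX)=\varprojlim_k\wh\CO_{Z_k,z},$$
and each $\wh\CO_{Z_k,z}\to\wh\CO_{Y,z}$ is surjective. These rings are inverse limits of finite-dimensional vector spaces, and inverse limits are exact on such spaces with continuous maps. So $H^0(\fX,\CO_\fX)\to\wh\CO_{Y,z}$ is surjective.

Lift a regular system of parameters of $\wh\CO_{Y,z}$ to functions $x_1,\dots,x_d$ on $\fX$. Put $x_0=s/\epsilon$, where $\epsilon$ is a trivialization of $L|_\fX$. The function $x_0$ cuts out $E$, and $x_1,\dots,x_d$ generate an $\fm_z$-primary ideal of $\wh\CO_{Z_1,z}$. Hence $(x_0,\dots,x_d)$ is an ideal of definition of $\fX$.

\step{Step 2. Algebraization.}
Let $\Lambda=\BC[[x_0,\dots,x_d]]$. By Step 1, $\fX$ is a closed formal subscheme of $X\times\mathrm{Spf}\,\Lambda$. By Grothendieck's existence theorem \cite[\S5]{EGA}, it is the completion of a closed subscheme $\CV\subset X\times\Spec\Lambda$, and $L$ is trivial on $\CV$. The complete local rings of $\CV$ at its closed points are those of $X$ at the points of $V$. As $V$ is connected, $\CV$ is integral of dimension $n$ and dominates $X$.

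The generic fiber of $\CV$ over its image in $\Spec\Lambda$ has dimension at least $n-(d+1)\ge1$. Spreading it out over a finitely generated $\BC$-algebra, we get a family of positive-dimensional null subschemes which dominates $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $L^N$ is globally generated. The associated morphism maps every null subscheme to a finite subscheme, which gives (B). Conditions (A) and (A$'$) are clear.

Conversely, assume (B) and one of (A), (A$'$). Then $L$ is nef, and we may assume that it is formally trivial. We use induction on $n=\dim X$. The hypotheses pass to pull-backs by Lemma \ref{pullback}. By Theorem \ref{descent} and resolution of singularities, we may assume that $X$ is a smooth variety.

\step{Step 1. The big case.}
Suppose that $L$ is $f$-big. Choose a very ample divisor $H$ such that $H-K_X$ is ample, and write $L^m\cong\CO_X(H+F)$ with $m>0$ and $F$ effective. For $j\ge0$, the relative Kodaira vanishing theorem gives $H^1(X,L^j(H))=0$. So
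$$H^0(X,L^{m+j})\to H^0(F,L^{m+j}|_F)$$
is surjective. By induction, $L|_F$ is semi-ample. As $L^m$ has no base point outside $F$, we conclude that $L$ is semi-ample.

\step{Step 2. Null curves.}
From now on, suppose that $L$ is not $f$-big. We claim that a very general point of $X$ lies on a null curve. Under (A$'$) this holds by hypothesis, so assume (A). If $\dim f(X)>0$, then $L$ is semi-ample on a general fiber by induction, and it is not big on any component of that fiber. The claim follows. If $f(X)$ is a point, we replace $L$ by a power which has a non-zero section. If this section vanishes nowhere, there is nothing to prove. Otherwise the claim follows from Proposition \ref{move}, whose hypothesis holds by induction.

\step{Step 3. Descent to lower dimension.}
The Hilbert scheme of $X/S$ has countably many components, each projective over $S$. By Step 2, there are a variety $H$ and a flat family of curves $U\subset X\times_SH$ whose general member is null, such that $\pi:U\to X$ is surjective. Cutting $H$ by general hyperplane sections, we may assume $\dim H=n-1$. Every member has $L$-degree zero, so it is null because $L$ is nef.

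Let $h:U\to H'$ be the Stein factorization of $U\to H$. By Lemma \ref{contraction}, $\pi^*L=h^*L'$ for a formally trivial $L'$. By Lemma \ref{pullback}, $L'$ satisfies (A) or (A$'$). So $L'$ is semi-ample by induction. Hence $\pi^*L$ is semi-ample, and so is $L$ by Theorem \ref{descent}.
\end{proof}

\section{On finite generation and Hodge line bundles}

\subsection{Finite generation}

For a nef line bundle $L$ on a projective scheme, let $\BE(L)$ be its exceptional locus \cite{Ke}. This is the union of the positive-dimensional subvarieties on which $L$ is not big. It is closed, and we give it the {\it reduced} structure.

\begin{cor}\label{keel}
{\rm (1)} A nef line bundle $L$ on a projective scheme is semi-ample if and only if $L|_{\BE(L)}$ is semi-ample and $L$ is torsion on every null subscheme of dimension one.

{\rm (2)} Let $f:X\to S$ be projective. A line bundle is $f$-semi-ample if and only if it is semi-ample on every reduced closed fiber and satisfies {\rm (B)}.
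\end{cor}

\begin{proof}
The conditions are necessary, and in both cases they imply (A). It remains to check (B) in (1). Choose $N$ such that $L^N|_{\BE(L)}$ is globally generated. Let $C$ be a connected null subscheme of dimension one. Then $C_\red\subset\BE(L)$, so $L^N$ is trivial on $C_\red$. By the logarithm, the kernel of $\Pic C\to\Pic C_\red$ is $H^1$ of the nilradical, which is torsion-free. Hence the torsion line bundle $L^N|_C$ is trivial.
\end{proof}

A nef and big line bundle on a normal projective variety has a finitely generated section ring if and only if it is semi-ample \cite[Theorem 2.3.15]{La}. So we obtain the following. It applies in particular to a nef and big Cartier multiple of $K_X+B+M$ for a generalized lc pair.

\begin{cor}\label{fg}
Let $L$ be a nef and big line bundle on a normal projective variety $X$. Then the ring
$$\bigoplus_{m\ge0}H^0(X,L^m)$$
is finitely generated if and only if $\kappa(V,L|_V)\ge0$ for every subvariety $V\subset\BE(L)$ and {\rm (B)} holds. \qed
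\end{cor}

The following classical examples show that no part of the criterion can be dropped.

\begin{exmp}\label{examples}
(1) Mumford's line bundle on a ruled surface \cite[Example 1.5.2]{La} is positive on every curve but is not ample. It satisfies (B), but neither (A) nor (A$'$).

(2) Blow up three very general points on each of three lines forming a triangle in $\BP^2$, and let $L=-K_X$. Then (A) holds, and $L$ is trivial on every irreducible null curve. But $L$ is not torsion on the strict transform of the triangle.

(3) Let $X$ be the ruled surface given by the non-split extension of $\CO$ by $\CO$ on an elliptic curve. Let $C$ be the section with $C^2=0$, and let $L=\CO_X(C)$. Then (A) holds, $C$ is the only null curve, and $L|_C$ is trivial. Since $\kappa(X,L)=0$, condition (B) fails on a thickening of $C$.

In (2) and (3), a multiple of $L$ equals $K_X+M$ with $M=-2K_X$ nef. So both failures occur for generalized klt pairs.
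\end{exmp}

\subsection{Hodge line bundles}

Let $X,D,\BV$ and $L$ be as in Theorem \ref{hodge-intro}. A complex variation can be replaced by the sum of itself and its conjugate, with the bigrading shifted so that the conjugate does not contribute to the deepest Hodge bundle. So we may assume that $\BV$ is real. After a Tate twist, its Hodge types $(p,q)$ satisfy $p+q=w$ and $p,q\ge0$, and $h^{w,0}=1$.

Let $j:X\setminus D\to X$ be the inclusion, $\CV$ the canonical extension, and $Q$ the polarization. The Hodge filtration extends to subbundles $F^p\subset\CV$, and $L=F^w$. For $x\in X$, let $I(x)$ index the components of $D$ through $x$. Let $N_i$, $i\in I(x)$, be the logarithms of the local monodromies, acting on $\CV(x)$. We use the following facts \cite{Sc,CK,CKS}.

\smallskip
(H1) Let $N=\sum y_iN_i$ with all $y_i>0$. Its monodromy filtration $W$, centered at $w$, does not depend on the $y_i$. After a choice of local coordinates, $(\CV(x),W,F)$ is a real mixed Hodge structure polarized by $N$, and each $N_i$ is a morphism of type $(-1,-1)$.

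(H2) On each stratum of $(X,D)$, the $\Gr^W_k$ are polarizable variations of Hodge structure.

(H3) Let $I\subset I(x)$, and let $W'$ be the monodromy filtration of $\sum_{i\in I}N_i$. Let $N'=\sum_{i\notin I}y_iN_i$ with all $y_i>0$. Then $W$ induces on $\Gr^{W'}_k$ the monodromy filtration of $N'$ centered at $k$.

\smallskip
Let $\CV(x)=\bigoplus I^{p,q}$ be the Deligne splitting. Here $0\le p,q\le w$. We have $L(x)=I^{w,k(x)}$ for one integer $k(x)\ge0$. The space $\bigoplus_pI^{p,0}$ has dimension $h^{0,w}=1$, so it equals
$$\ell(x):=I^{w-k(x),0}=N^{k(x)}L(x).$$
All $N_i$ kill $\ell(x)$. Thus $\ell(x)$ is a line in the stalk $(j_*\BV_\BC)_x=\bigcap\ker N_i$. Since $L(x)$ is primitive, (H1) gives
\begin{equation}\label{pairing}
Q\big(L(x),\ol{\ell(x)}\big)\ne0.
\end{equation}

The idea that $L$ is flat along null curves goes back to Green--Griffiths--Robles; see the account in \cite[\S1.1]{BFMT}. We need it in the following form, with no rationality assumption.

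\begin{lem}\label{flat}
Let $C\subset X$ be a connected reduced null subscheme of dimension one. The lines $\ell(x)$, $x\in C$, form a local system $\ell\subset(j_*\BV_\BC)|_C$ of rank one. It is unitary on the normalization of each component of $C$.
\end{lem}

\begin{proof}
Let $C'$ be the normalization of a component, and let $I$ index the components of $D$ containing it. Let $C^\circ\subset C'$ be the open set where $I(x)=I$. The endomorphism $N_I=\sum_{i\in I}N_i$ of $\CV|_{C'}$ has constant Jordan type. So its monodromy filtration $W'$ consists of subbundles. Let $k$ be the largest integer such that $N_I^kL\ne0$ generically on $C'$, and put $\ell'=N_I^kL$.

\step{Step 1. The line $\ell'(x)$ is non-zero in $\Gr^{W'}_{w-k}$ for every $x\in C'$.}
By strictness,
$$N_I^kF^w=\im N_I^k\cap F^{w-k}$$
at every point. Under specialization, the dimension of the left side can only drop, and that of the right side can only jump. So $N_I^kL(x)\ne0$ for all $x$. Also $L(x)\not\subset\im N_I$, because $F^{w+1}=0$. The spaces $\ker N_I^k$ and $\im N_I$ are mixed Hodge substructures, and $L(x)=I^{w,k(x)}$ is a line. Hence $L(x)$ does not lie in their sum. On the other hand, the Jordan form gives
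$$\ker N_I^{k+1}\subset W'_{w+k},\qquad\ker N_I^{k+1}\cap W'_{w+k-1}\subset\ker N_I^k+\im N_I.$$
So $L(x)$ has non-zero image in $\Gr^{W'}_{w+k}$, which $N_I^k$ maps isomorphically onto $\Gr^{W'}_{w-k}$.

In particular, $\ell'$ is a subbundle isomorphic to $L|_{C'}$, and $\ell'(x)=\ell(x)$ for $x\in C^\circ$.

\step{Step 2. Flatness on $C^\circ$.}
The bundle $\Gr^{W'}_{w-k}$ on $C'$ is the canonical extension of a polarizable variation on $C^\circ$ with unipotent local monodromies. By Step 1, the image of $\ell'$ is the extension of its deepest Hodge bundle. It has degree zero. By Griffiths' curvature formula, it is therefore flat and unitary \cite{Pe}.

Now let $\sigma$ be a local section of $\ell'$ on $C^\circ$. It lies in $\bigcap_{i\in I}\ker N_i$, which carries the flat connection of $j_*\BV_\BC$. By Griffiths transversality, the derivative of $\sigma$ lies in $F^{w-k-1}\cap W'_{w-k}$. This space injects into $\Gr^{W'}_{w-k}$, because
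$$F^{w-k-1}\cap W'_{w-k-1}=I^{w-k-1,0}=0.$$
So the derivative of $\sigma$ lies in $\ell'$. Thus $\ell'$ is flat and unitary on $C^\circ$.

\step{Step 3. The remaining points.}
Let $x\in C'\setminus C^\circ$. On $\Gr^{W'}$ and on $\bigcap_{i\in I}\ker N_i$, the connection along $C'$ is logarithmic at $x$. Its residue is a non-zero multiple of $N'=\sum_{i\notin I}a_iN_i$, where the $a_i>0$ are the local intersection numbers with the other components of $D$ through $x$. This nilpotent residue preserves the line $\ell'(x)$, so it kills it. By (H3), the image of $\ell'(x)$ in $\Gr^{W'}_{w-k}$ has weight at most $w-k$. But $\ell'(x)\subset I^{w-k,\,k(x)-k}$, and its image is non-zero. So $k(x)=k$ and $\ell'(x)=\ell(x)$.

Near $x$, the bundle $\ell'$ has a holomorphic flat generator, since its residue is zero. A holomorphic flat section of a logarithmic connection with nilpotent residue is determined by its value at $x$. So this generator is the restriction of a germ in $\ell(x)\subset(j_*\BV_\BC)_x$.

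Thus, at every point $x\in C$, a germ spanning $\ell(x)$ spans $\ell(y)$ for all nearby $y$ on every branch of $C$.
\end{proof}

\begin{thm}\label{hodge}
The line bundle $L$ is semi-ample if and only if it satisfies {\rm (A)} or {\rm (A$'$)}, and there is $N>0$ such that $L^N$ is trivial on every reduced null subscheme of dimension one.
\end{thm}

\begin{proof}
By Theorem \ref{main}, we only have to deduce (B). Let $\widetilde C$ be a connected null subscheme of dimension one, with reduction $C$. Sections of $j_*\BV_\BC$ are holomorphic sections of $\CV$. By Lemma \ref{flat} and \eqref{pairing}, the polarization gives an isomorphism of analytic line bundles
$$L^{-1}|_{\widetilde C}\cong\ol\ell\ot_\BC\CO_{\widetilde C}.$$
By hypothesis, $\ol\ell^{\,N}\ot\CO_C$ has a nowhere vanishing holomorphic section. Since $\ell$ is unitary on each normalized component, this section is flat, by the maximum principle. So the local system $\ol\ell^{\,N}$ is trivial. Hence $L^N|_{\widetilde C}$ is trivial, analytically and therefore algebraically.
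\end{proof}

Lastly, consider a klt-trivial fibration in the sense of \cite{Am} over a smooth projective variety $Y$ to which the moduli b-divisor descends. The boundary need not be effective on the generic fiber. The moduli part $M_Y$ is nef by Kawamata's semi-positivity theorem. The proof of that theorem provides an alteration $\tau:Y'\to Y$ such that $\tau^*M_Y$ is $\BQ$-linearly equivalent to a line bundle as in Theorem \ref{hodge-intro} (\cite{Ka}, \cite[\S5]{Am}; see also \cite{BFMT}).

\begin{cor}\label{moduli}
The moduli part $M_Y$ is semi-ample if and only if it satisfies {\rm (A)} or {\rm (A$'$)}, and a fixed positive Cartier multiple of it is trivial on every reduced null subscheme of dimension one.
\end{cor}

\begin{proof}
The conditions are necessary. They pass to $\tau^*M_Y$, which is then semi-ample by Theorem \ref{hodge}. We conclude by Lemma \ref{pullback}\,(2).
\end{proof}

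\end{document}
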